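\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbW}{\mathbb W}
\newcommand{\cH}{\mathcal H}
\newcommand{\sz}{\hat\sigma^{\mathsf z}}
\newcommand{\sx}{\hat\sigma^{\mathsf x}}
\newcommand{\bn}{\mathbf n}
\newcommand{\bfm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Folded currents and the critical gap]{Folded Currents and the Critical
Gap of the Transverse Field Ising Model}
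\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space-time switching lemma of \cite{CI} expresses truncated correlations of
the transverse field Ising model through pairs of currents which fail to reach
the ghost site. We use folded currents, in which the two halves of a single
current play the role of the two replicas, and a mirror that of the ghost site. This determines the order of the
spectral gap at and above the quantum critical point of the nearest neighbour
model on $\Z^d$, $d\ge3$. In a box of radius $L$ the gap is of order
$(\lambda-\lambda_c)^{1/2}+1/L$, up to constants if $d\ge4$ and up to
logarithms if $d=3$. The critical two-point function decays with the power
$d-1$, both in space and in imaginary time. Thus $z=1$, $\nu=1/2$ and $\eta=0$.
\end{abstract}

\maketitle

\section{The model and the main results}

Throughout the paper $d\ge3$. Given a finite set $\Lambda\subset\Z^d$ and a
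transverse field $\lambda>0$, consider the Hamiltonian with open boundary
conditions
\begin{equation}\label{eq:H}
-\cH_\Lambda=\sum_{\{i,j\}\subset\Lambda:\ i\sim j}\sz_i\sz_j
+\lambda\sum_{i\in\Lambda}\sx_i ,
\end{equation}
where $\sz,\sx$ are Pauli matrices and $i\sim j$ denotes nearest neighbours.
By the Perron--Frobenius theorem there is a unique normalized ground state
$\Omega$ with strictly positive entries in the $\mathsf z$-basis. Let $E_0$ be
its energy, and let $\Delta_\Lambda$ be the distance from $E_0$ to the next
eigenvalue. We write $\Lambda_L=\{-L,\dots,L\}^d$ and
$\Delta_L=\Delta_{\Lambda_L}$. This sequence is non-increasing
(Lemma~\ref{lem:Q}), and $\Delta_\infty$ denotes its limit.

The two-point function in imaginary time is
\[
G_\Lambda\big((i,s),(j,t)\big)
=\la\Omega,\sz_i\,\e^{-|t-s|(\cH_\Lambda-E_0)}\,\sz_j\,\Omega\ra .
\]
It increases, as $\Lambda\uparrow\Z^d$, to a translation invariant limit $G$,
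and we abbreviate $G(i,t)=G((0,0),(i,t))$. The susceptibility $\chi$ and the
correlation length $\xi$ are given by
\[
B(i)=\int_\R G(i,t)\,\dd t,\qquad \chi=\sum_{i\in\Z^d}B(i),\qquad
\frac1\xi=-\lim_{n\to\infty}\frac1n\log G(ne_1,0).
\]
The quantum critical point is $\lambda_c=\inf\{\lambda:\chi<\infty\}\in(0,\infty)$.
By \cite{BG,CI} it is also the threshold for spontaneous magnetization. Set
\[
\delta=\lambda-\lambda_c,\qquad
\ell(t)=\begin{cases}1,& d\ge4,\\ \log(2+t),& d=3.\end{cases}
\]
All constants $c,C\in(0,\infty)$ depend only on $d$ and may change from line to
line. We prove two theorems.

\begin{bigthm}\label{thm:A}
Let $0\le\delta\le1$ and $L\in\{1,2,\dots,\infty\}$, and suppose that
$m=\delta^{1/2}+1/L$ is not zero. Then
\begin{equation}\label{eq:A1}
c\,m\,\ell(1/m)^{-3/2}\ \le\ \Delta_L\ \le\ C\,m\,\ell(1/m)^{3/2}.
\end{equation}
Moreover, for $0<\delta\le1$,
\begin{equation}\label{eq:A2}
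c\,\delta^{-1/2}\ \le\ \xi\ \le\ C\,\delta^{-1/2}\,\ell(1/\delta)^{3/2}.
\end{equation}
\end{bigthm}

\begin{bigthm}\label{thm:B}
Let $\lambda=\lambda_c$. For $(i,t)\in\Z^d\times\R$ and
$\varrho=1+|i|_\infty+|t|$,
\begin{equation}\label{eq:B}
c\,\ell(\varrho)^{-6}\varrho^{1-d}\ \le\ G(i,t)\ \le\
C\,\ell(\varrho)\,\varrho^{1-d}.
\end{equation}
\end{bigthm}

The critical exponents are customarily defined by $\xi\approx\delta^{-\nu}$,
$\Delta_\infty\approx\delta^{z\nu}$, $\Delta_L(\lambda_c)\approx L^{-z}$ and
$G(i,0)\approx|i|^{-(d+z-2+\eta)}$. The two theorems therefore give $z=1$,
$\nu=1/2$ and $\eta=0$ in every dimension $d\ge3$. These values have been
predicted since the 1970s \cite{He,Su}; see also \cite{Sa}. In dimension one
the exponents follow from the exact solution \cite{Pf}. For $d\ge3$ the
susceptibility exponent $\gamma=1$ was obtained by Bj\"ornberg \cite{Bj}.
Standard arguments give $c\chi^{-1}\le\Delta_\infty\le C\chi^{-1/2}$, so his
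theorem places $z\nu$ in $[1/2,1]$, and exponential clustering \cite{HK,NS}
gives $z\ge1$. As far as we know, none of $z$, $\nu$, $\eta$ or $z\nu$ had been
determined for \eqref{eq:H} in any dimension $d\ge2$.

The difficulty is that no symmetry exchanges space and imaginary time. The
infrared bound yields the expected decay in space, but in time it only yields
$G(0,t)\le C/|t|$. A lower bound on the gap of the right order needs much
faster decay in time, and such decay is itself a form of the statement $z=1$.
We resolve this by proving two inequalities. A mirror in time bounds the gap of
a box in terms of the decay of $G(0,t)$. Mirrors in space bound $G(0,t)$ in
terms of the gaps of boxes. The two inequalities improve each other until they
reach the correct exponent.

We do not treat $d=2$ or the ordered side of the transition, and the powers of
the logarithms in $d=3$ are not expected to be optimal. The boundary conditions
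matter in \eqref{eq:A1}: on a torus with $d\ge4$ the critical gap is predicted
to be of order $L^{-d/3}$ \cite{LKAKS}.

Section~\ref{S:geom} sets up the currents and lists the known results that we
use. Section~\ref{S:switch} contains the switching lemma across a mirror and
the two inequalities. In Section~\ref{S:gap} we turn them into a closed bound
on the decay in time. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in
Section~\ref{S:proofs}, which ends with a consequence for the lowest
excitation.

\smallskip
{\bf Bibliographical remarks.}
(a) Lemma~\ref{lem:fold} is analogous to the space-time switching lemma of Crawford and Ioffe
\cite[Theorem~3.1]{CI}, which extends the classical lemma of \cite{GHS,Ai}. A
closely related representation was found independently in \cite{BG}. The
insertion of even currents in Case~3 below resembles the insertion of an
even number of arrivals in \cite[Section~5]{CI}.

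(b) Folded currents were introduced for classical models in \cite{ADTW}. The
idea of averaging the Simon--Lieb inequality over the region which is not
connected to a mirror is due to Duminil-Copin and Panis \cite{DP}. They used it
to prove $\eta=0$ and $\nu=1/2$ for the isotropic classical model in dimension
at least four; see \cite{Pa} for further classical results on the mass. Their
estimates do not pass to the quantum limit, because one coupling diverges there
and because they use reflections which exchange the axes. What is new here is
the version of their inequality in continuous time (Theorem~\ref{thm:time}),
its spectral form (Theorem~\ref{thm:gap}), and the argument which replaces the
missing symmetry (Theorem~\ref{thm:decay}).

\section{Space-time currents and mirrors}\label{S:geom}

\subsubsection{The time grid}
We work with currents on a grid and remove the grid at the end of each
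argument. Let $T$ be an integer and $\eps=2^{-k}$. Consider the classical Ising
model with free boundary conditions on
\[
V=\Lambda\times(\eps\Z\cap[-T,T]).
\]
A \emph{space edge} joins $(i,t)$ to $(j,t)$ for $i\sim j$ and has coupling
$\eps$. A \emph{time edge} joins $(i,t)$ to $(i,t+\eps)$ and has coupling
$K_\eps$, where $\e^{-2K_\eps}=\tanh(\lambda\eps)$. Note that
\begin{equation}\label{eq:cosh}
\cosh^2K_\eps\ \ge\ \frac1{4\lambda\eps}.
\end{equation}
By the Lie--Trotter formula, the two-point function of this model converges as
$\eps\downarrow0$, uniformly in the two times, to a continuous function. This
function increases to $G_\Lambda$ as $T\uparrow\infty$. The same holds if
$\Lambda$ is replaced by a torus. Time edges without current play the role of
the blocking marks of \cite{CI}.

\subsubsection{Currents}
Let $V$ be any finite graph with couplings $K_e\ge0$, and let $g(u,v)$ be its
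Ising two-point function at zero field. For $S\subset V$, let $g_S(u,v)$ be the
two-point function of the subgraph induced by $S$. We set $g_S(u,v)=0$ unless
$u,v\in S$.

A current $\bn$ assigns a non-negative integer to each edge. Its weight is
$w(\bn)=\prod_eK_e^{\bn_e}/\bn_e!$, and its set of sources $\partial\bn$
consists of the vertices of odd total degree. Put
$Z=\sum_{\partial\bn=\emptyset}w(\bn)$ and
\[
\bbW^{uv}[A]=\frac1Z\sum_{\partial\bn=\{u\}\sd\{v\}}w(\bn)\,\one_A(\bn).
\]
The total mass of $\bbW^{uv}$ is $g(u,v)$. For $u=v$ we obtain the sourceless
probability measure $\bbP$, with expectation $\bbE$.

\subsubsection{Mirrors}
Suppose that $V$ is a disjoint union $V_-\cup\bbH\cup V_+$, with no edges
between $V_-$ and $V_+$. Suppose also that an involution $\theta$ preserves the
couplings, fixes every vertex of $\bbH$ and exchanges $V_-$ with $V_+$. We call
$\bbH$ a \emph{mirror}. The \emph{folded current} is
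\[
\bfm_e=\bn_e+\bn_{\theta e},
\]
defined on the edges with an end-point in $V_-$. Let $\mathsf S=\mathsf S(\bn)$
be the set of vertices of $V_-$ which are not joined to $\bbH$ by edges with
$\bfm_e>0$. For $u,v\in V_-$ we write
\[
g^-(u,v)=g(u,v)-g(u,\theta v).
\]

\subsubsection{Known results}
We use the following facts. The first three hold on the grid and pass to the
limit.

\begin{itemize}
\item[(K1)] \emph{Griffiths and FKG inequalities.} In particular, $G_\Lambda$
is non-negative, increasing in $\Lambda$ and decreasing in $\lambda$. Also
$G(u,w)\ge G(u,v)G(v,w)$, so $\xi$ is well defined and
$G(ne_1,0)\le\e^{-n/\xi}$.

\item[(K2)] \emph{Monotonicity} \cite{MMS}. The function $G(i,t)$ is
non-increasing in $|t|$, and $G(i,t)\le G(j,t)$ whenever $|j|_1\le|i|_\infty$.

\item[(K3)] \emph{Reflection positivity} \cite{FILS}, through sites and through
bonds. For $\delta>0$ the plane sums $f(n)=\sum_{j:\,j_1=n}B(j)$ satisfy
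$f(n)^2\le f(n-1)f(n+1)$ for $n\ge1$.

\item[(K4)] \emph{Infrared bound} \cite[Theorem~4.1]{DLS}, \cite{Bj}. For
$\delta>0$ and $k\in[-\pi,\pi]^d$ one has $\widehat B(k)\le C|k|^{-2}$.

\item[(K5)] \emph{Susceptibility} \cite{Bj}. For $0<\delta\le1$ one has
$c/\delta\le\chi\le C\ell(1/\delta)/\delta$.

\item[(K6)] \emph{Exponential clustering} \cite{HK,NS}. If $0\le\delta\le1$ and
$\Delta_\Lambda\ge\gamma$ for some $\gamma\in(0,1]$, then
$G_\Lambda((i,0),(j,0))\le C_\gamma\e^{-c\gamma|i-j|}$, where $C_\gamma$ does
not depend on $\Lambda$.
\end{itemize}

In \cite{Bj}, (K5) is stated as the critical point is approached along a line
on which the coupling and the field both vary. A rescaling of time gives the
form above for small $\delta$, and monotonicity extends it to $(0,1]$. Both
(K4) and (K5) are stated there for the periodic limit, which equals $G$ by the
remark after Lemma~\ref{lem:SL}.

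\emph{From now on $0<\delta\le1$.} The critical point is reached by continuity
in Section~\ref{S:proofs}.

Let $n=\lfloor|i|_\infty/2d\rfloor$. By (K2),
\begin{equation}\label{eq:avg}
G(i,t)\le|\Lambda_n|^{-2}\sum_{j,j'\in\Lambda_n}G(j-j',t).
\end{equation}
By (K4), $\sum_{j,j'\in\Lambda_n}B(j-j')\le C(1+n)^{d+2}$. Integrating
\eqref{eq:avg} over $t$, and then using monotonicity in $|t|$, we get
\begin{equation}\label{eq:IR}
B(i)\le C(1+|i|)^{2-d},\qquad G(i,t)\le\frac{C(1+|i|)^{2-d}}{|t|}.
\end{equation}
A central role is played by the autocorrelation function
\[
\Gamma(s)=G(0,s).
\]
By \eqref{eq:IR}, $\int_0^\infty\Gamma\le C$ and $\Gamma(s)\le C/s$. We fix an
integer $s_0=s_0(d)\ge1$ such that $\Gamma(2s_0)\le1/4$ for all
$\delta\in(0,1]$.

\section{Switching across a mirror and two correlation inequalities}
\label{S:switch}

\subsubsection{The mirror as a ghost site}
In \cite{CI} a truncated correlation is the weight of those pairs of currents
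in which the sources are not connected to the ghost site. Here the two halves
of one current form the pair.

\begin{lemma}\label{lem:fold}
For $u,v\in V_-$,
\begin{equation}\label{eq:fold}
\bbW^{uv}[u\notin\mathsf S]=g(u,\theta v),\qquad
\bbW^{uv}[u\in\mathsf S]=g^-(u,v).
\end{equation}
In particular, $\bbP(u\notin\mathsf S)=g(u,\theta u)$. Moreover, for every
$S\subset V_-$ which contains $u$,
\begin{equation}\label{eq:cond}
\bbW^{uv}[\mathsf S=S]=\bbP(\mathsf S=S)\,g_S(u,v).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\bfm$ and the current on the edges inside $\bbH$. Regard $\bfm$ as a
multigraph with $\bfm_e$ parallel copies of $e$. Splitting $\bfm$ into $\bn_e$
and $\bn_{\theta e}$ amounts to colouring each copy ``$-$'' or ``$+$'', and all
colourings carry the same weight.

Suppose that $v\notin\mathsf S$. Take the first self-avoiding path from $v$ to
$\bbH$ in the multigraph, with respect to an order which depends only on
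$\bfm$, and exchange the two colours along it. This is an involution. It
changes the parities of the degrees of $v$ and $\theta v$, and no other
parities. Hence
\[
\bbW^{uv}[v\notin\mathsf S]=\bbW^{u,\theta v}[v\notin\mathsf S].
\]
If the sources are $u$ and $\theta v$, then they are joined through $\bbH$, so
$v\notin\mathsf S$ automatically. If the sources are $u$ and $v$, then
$u\in\mathsf S$ if and only if $v\in\mathsf S$. This proves \eqref{eq:fold}.

On $\{\mathsf S=S\}$, no current leaves $S$ or $\theta S$, and the event imposes
no other condition on the current inside $S$. The sum over this current
therefore factors out. Its values with and without the sources have ratio
$g_S(u,v)$, which gives \eqref{eq:cond}.
\end{proof}

We also need the Simon--Lieb inequality \cite{Si80,Li}, in the form used in
\cite{DT}. We include the proof, because the factor $\tanh K_{uv}$ matters on
time edges.

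\begin{lemma}\label{lem:SL}
For $x\in S\subset V$ and $y\in V$,
\begin{gather}
\bbW^{xy}[\bn\text{ joins $x$ to $y$ inside $S$}]\le g_S(x,y),
\label{eq:inside}\\
g(x,y)\le g_S(x,y)+\sum_{u\in S,\ v\notin S}g_S(x,u)\tanh(K_{uv})\,g(v,y).
\label{eq:SL}
\end{gather}
\end{lemma}

\begin{proof}
Let $\bn'$ be a current on $S$. Write $x\leftrightarrow u$ if $\bn+\bn'$ joins
$x$ to $u$ inside $S$. The switching lemma for nested graphs
\cite[Lemma~2.2]{ADS} states that, for $u\in S$ and $A\subset V$,
\begin{equation}\label{eq:sw}
\sum_{\substack{\partial\bn=A\\ \partial\bn'=\emptyset}}
w(\bn)w(\bn')\one_{\{x\leftrightarrow u\}}
=\sum_{\substack{\partial\bn=A\sd\{x\}\sd\{u\}\\ \partial\bn'=\{x\}\sd\{u\}}}
w(\bn)w(\bn').
\end{equation}
Sum over pairs with $\partial\bn=\{x\}\sd\{y\}$ and $\partial\bn'=\emptyset$,
and divide by the two sourceless sums. The total is $g(x,y)$. By \eqref{eq:sw},
the pairs with $x\leftrightarrow y$ contribute $g_S(x,y)$. This gives
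\eqref{eq:inside}.

For any other pair, the set $\{u:x\leftrightarrow u\}$ contains exactly one
source. Hence $\bn_{uv}$ is odd for some $u$ in this set and some $v\notin S$.
The sum of $K_{uv}^n/n!$ over odd $n$ is $\tanh K_{uv}$ times the sum over even
$n$. Changing the parity of $\bn_{uv}$ changes the sources by $\{u,v\}$ and does
not affect the event $\{x\leftrightarrow u\}$. Drop the parity constraint and
apply \eqref{eq:sw} to obtain \eqref{eq:SL}.
\end{proof}

Apply \eqref{eq:SL} on a large torus, with $S$ the part of the grid above
$\Lambda_n$. For $x=(i,s)$ and $y$ above $\Lambda_n$, it shows that the ground
state two-point function of the torus lies between $G_{\Lambda_n}(x,y)$ and
$G_{\Lambda_n}(x,y)+C\sum_{|j|_\infty=n}B(j-i)$. Thus, when $\chi<\infty$, the
periodic two-point functions converge to $G$.

\subsubsection{Mirrors in space}
For an integer $r\ge1$, let $\Theta_r$ be the set of the $2d$ reflections in
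the hyperplanes $\{i_a=\pm(r+1)\}$, $a=1,\dots,d$.

\begin{theorem}\label{thm:space}
For $x,y\in\Lambda_r\times\R$,
\begin{equation}\label{eq:space}
G(x,y)\le G_{\Lambda_r}(x,y)+\sum_{\theta\in\Theta_r}G(x,\theta y).
\end{equation}
\end{theorem}

\begin{proof}
Work on the grid above a large torus of even side. Each $\theta\in\Theta_r$ has
a mirror, which consists of the given hyperplane and the antipodal one. Let
$V_-$ be the side containing $\Lambda_r$.

A current with sources $x,y$ either joins them above $\Lambda_r$, or joins $x$
to one of the $2d$ hyperplanes. In the second case $x\notin\mathsf S$ for the
corresponding mirror. Bound the first case by \eqref{eq:inside} and the second
by \eqref{eq:fold}. Then remove the grid and let the torus grow.
\end{proof}

\subsubsection{A mirror in time}
Now let $\theta(j,t)=(j,-t)$ and
$G^-_\Lambda(u,v)=G_\Lambda(u,v)-G_\Lambda(u,\theta v)$. For $j,j'\in\Lambda$
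put
\[
M_{jj'}=\one_{\{j\sim j'\}}+16\lambda\,\one_{\{j=j'\}}.
\]

\begin{theorem}\label{thm:time}
Let $\Lambda$ be finite, let $n>s_0$ be an integer, and let $x=(i,-n)$ and
$y=(k,n)$ with $i,k\in\Lambda$. Then
\begin{multline}\label{eq:time}
\big(1-\Gamma(2n)\big)G_\Lambda(x,y)\le
\sum_jG^-_\Lambda\big(x,(j,-s_0)\big)\,G_\Lambda\big((j,-s_0),y\big)\\
+\int_{s_0}^\infty\Gamma(2s)\sum_{j,j'}G^-_\Lambda\big(x,(j,-s)\big)\,M_{jj'}\,
G_\Lambda\big((j',-s),y\big)\,\dd s .
\end{multline}
\end{theorem}

\begin{proof}
Work on the grid with $T>n$. The mirror is $\bbH=\Lambda\times\{0\}$, and $V_-$
consists of the vertices with negative times. Put $p(v)=g(v,\theta v)$. If $v$
has time $-s$, then $p(v)\le\Gamma(2s)+o(1)$ as $\eps\downarrow0$, uniformly in
$v$. So we may assume that $p(v)\le1/2$ whenever $s\ge s_0$.

Let $\mathsf S'$ be the set of vertices of $\mathsf S$ with time at most
$-s_0$. On the event $\{x\in\mathsf S\}$ apply \eqref{eq:SL} with
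$S=\mathsf S'$, and note that $y\notin\mathsf S'$. Take the expectation, using
$g_{\mathsf S'}\le g_{\mathsf S}$ and Lemma~\ref{lem:fold}. We obtain
\begin{equation}\label{eq:avgSL}
(1-p(x))\,g(x,y)\le\sum_{(u,v)}\tanh(K_{uv})\,D(u,v)\,g(v,y),
\end{equation}
where the sum is over oriented edges such that $u$ has time at most $-s_0$, and
\[
D(u,v)=\bbE\big[\one_{\{v\notin\mathsf S'\}}\,g_{\mathsf S}(x,u)\big]
=\bbW^{xu}[x\in\mathsf S,\ v\notin\mathsf S'].
\]
There are three kinds of edges.

\smallskip
\noindent\textsc{Case 1}: \emph{$u$ has time $-s_0$ and $v$ has time
$-s_0+\eps$.} We use $\tanh K_{uv}\le1$ and $D(u,v)\le g^-(x,u)$. These edges
give the first sum in \eqref{eq:time}.

\smallskip
In the remaining two cases $v$ has time at most $-s_0$, so that
$D(u,v)=\bbW^{xu}[x\in\mathsf S,v\notin\mathsf S]$. Let $\mathsf C$ be the
cluster of $x$ in the folded current. On $\{x\in\mathsf S\}$ it contains $u$ and
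avoids $\bbH$. Condition on $\mathsf C$ and on the current on all edges which
touch $\mathsf C\cup\theta\mathsf C$. What remains is a sourceless current on
$V\setminus(\mathsf C\cup\theta\mathsf C)$, and this graph has the same mirror.
By Lemma~\ref{lem:fold} and Griffiths' inequality, if $v\notin\mathsf C$, then
\begin{equation}\label{eq:pv}
\text{the conditional probability of $\{v\notin\mathsf S\}$ is at most $p(v)$.}
\end{equation}
If $v\in\mathsf C$, this probability is zero.

\smallskip
\noindent\textsc{Case 2}: \emph{$uv$ is a space edge.} By \eqref{eq:pv} and
\eqref{eq:fold},
\[
\tanh(K_{uv})\,D(u,v)\le\eps\,p(v)\,g^-(x,u).
\]

\smallskip
\noindent\textsc{Case 3}: \emph{$e=uv$ is a time edge.} Now $\tanh K_{uv}$ is
close to one, and the factor $\eps$ must come from the absence of current on
$e$. By \eqref{eq:pv} and $p(v)\le1/2$,
\[
D(u,v)\le\frac{p(v)}{1-p(v)}\,D'\le2p(v)D',\qquad
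D'=\bbW^{xu}[x\in\mathsf S,\ v\in\mathsf S\setminus\mathsf C].
\]
Every current counted in $D'$ has $\bn_e=\bn_{\theta e}=0$. Replace these two
zeros by arbitrary even numbers. The sources do not change. The operation can
only merge the clusters of $x$ and $v$, neither of which reaches $\bbH$, so
$x$ remains in $\mathsf S$. Different currents have disjoint sets of images,
and the images of $\bn$ have total weight $w(\bn)\cosh^2K_\eps$. Therefore
\[
D'\cosh^2K_\eps\le\bbW^{xu}[x\in\mathsf S]=g^-(x,u).
\]
By \eqref{eq:cosh} we conclude that
\[
\tanh(K_{uv})\,D(u,v)\le8\lambda\eps\,p(v)\,g^-(x,u).
\]

Each $u$ has at most two neighbours in the time direction. Insert the three
bounds into \eqref{eq:avgSL} and let $\eps\downarrow0$. Cases 2 and 3 form a
Riemann sum, whose limit is bounded by the integral in \eqref{eq:time} for the
time interval $[-T,T]$. Finally let $T\uparrow\infty$. Dominated convergence
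applies because $\Gamma$ is integrable.
\end{proof}

\section{The gap and the decay in imaginary time}\label{S:gap}

\subsubsection{Spectral preliminaries}
Let $G_\Lambda(t)$ be the matrix with entries $G_\Lambda((i,0),(j,t))$. Put
$B_\Lambda=\int_\R G_\Lambda(t)\,\dd t$, and let $\chi_\Lambda=\|B_\Lambda\|$ be
its operator norm. A single spin has $\chi_{\{0\}}=1/\lambda$. Hence, by (K1)
and \eqref{eq:IR},
\begin{equation}\label{eq:chiL}
1/\lambda\le\chi_{\Lambda_L}\le\min\{\chi,\,CL^2\}.
\end{equation}

By the spin flip symmetry, each $\sz_i\Omega$ is orthogonal to $\Omega$. So for
$a\in\R^\Lambda$ there is a positive measure $\rho_a$ on
$[\Delta_\Lambda,\infty)$ such that
\[
\la a,G_\Lambda(t)a\ra=\int\e^{-E|t|}\rho_a(\dd E),\qquad
\la a,B_\Lambda a\ra=2\int E^{-1}\rho_a(\dd E).
\]
With $O=\sum_ia_i\sz_i$, the usual sum rule reads
\begin{equation}\label{eq:sum}
\int E\,\rho_a(\dd E)=\tfrac12\la\Omega,[O,[\cH_\Lambda,O]]\Omega\ra
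=2\lambda\sum_ia_i^2\la\Omega,\sx_i\Omega\ra\le2\lambda\|a\|^2 .
\end{equation}
Using $E^{-1}\le E/\Delta_\Lambda^2$ and the Cauchy--Schwarz inequality
respectively, we deduce that
\begin{equation}\label{eq:upper}
\Delta_\Lambda^2\,\chi_\Lambda\le4\lambda,\qquad
\la a,G_\Lambda(0)a\ra^2\le\lambda\|a\|^2\la a,B_\Lambda a\ra .
\end{equation}

Let $P$ be the projection onto the first excited level of $\cH_\Lambda$, and put
\[
Q_\Lambda(i,j)=\la\sz_i\Omega,P\,\sz_j\Omega\ra
=\lim_{t\to\infty}\e^{\Delta_\Lambda t}\,G_\Lambda(t)_{ij}.
\]
This matrix is positive semidefinite and has non-negative entries. The next
lemma is the argument of \cite{Si73}.

\begin{lemma}\label{lem:Q}
The matrix $Q_\Lambda$ is not zero, and
$\|Q_\Lambda\|\le\Delta_\Lambda\chi_\Lambda/2$. Moreover, $\Delta_\Lambda$ is
non-increasing in $\Lambda$.
\end{lemma}

\begin{proof}
The norm bound follows from $B_\Lambda\ge2Q_\Lambda/\Delta_\Lambda$, in the
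sense of quadratic forms.

The entries of $\Omega$ are positive, so the vectors
$\prod_{i\in A}\sz_i\,\Omega$, $A\subset\Lambda$, span the whole space. Choose
$A$ for which this vector is not annihilated by $P$. The covariance of
$\prod_{i\in A}\sigma_i$ at times $0$ and $t$ is then at least a positive
multiple of $\e^{-\Delta_\Lambda t}$. The functions
$\sum_{i\in A}\sigma_i\pm\prod_{i\in A}\sigma_i$ are increasing. By the FKG
inequality the same covariance is therefore at most
$\sum_{i,j\in A}G_\Lambda(t)_{ij}$. Hence $Q_\Lambda\ne0$.

It follows that $\Delta_\Lambda$ is the exact rate of decay of
$\sum_{i,j}G_\Lambda(t)_{ij}$. Monotonicity is now a consequence of (K1).
\end{proof}

\subsubsection{From decay in time to the gap}
For $\tau>0$ define
\[
I(\tau)=1+\int_0^\infty\min\{s,\tau\}\,\Gamma(s)\,\dd s .
\]
The function $I$ is non-decreasing, $I(\tau)/\tau$ is non-increasing, and
$I(\tau)\le1+C\tau$.

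\begin{theorem}\label{thm:gap}
For every finite $\Lambda$, with $\Delta=\Delta_\Lambda$,
\begin{equation}\label{eq:res}
1\le C\,\|Q_\Lambda\|\,\Delta\,I(1/\Delta).
\end{equation}
Consequently,
\begin{equation}\label{eq:gap}
\Delta^{-2}\le C\,\chi_\Lambda\,I(1/\Delta).
\end{equation}
\end{theorem}

\begin{proof}
Write $Q=Q_\Lambda$. Multiply \eqref{eq:time} by $\e^{2\Delta n}$ and let
$n\to\infty$. The left-hand side tends to $Q(i,k)$. For fixed $s$,
\begin{align*}
\e^{\Delta n}G^-_\Lambda\big(x,(j,-s)\big)&\to
(\e^{\Delta s}-\e^{-\Delta s})\,Q(i,j),\\
\e^{\Delta n}G_\Lambda\big((j',-s),y\big)&\to\e^{-\Delta s}\,Q(j',k).
\end{align*}
The product of the two expressions on the left is at most
$\e^{2\Delta n-\Delta|n-s|-\Delta(n+s)}\le1$, and $\Gamma$ is integrable. By
dominated convergence, $Q\le QWQ$ entry by entry, where
\[
W=(1-\e^{-2\Delta s_0})\,\mathrm{Id}
+M\int_{s_0}^\infty(1-\e^{-2\Delta s})\,\Gamma(2s)\,\dd s .
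\]
All entries are non-negative, so $\|Q\|\le\|QWQ\|\le\|Q\|^2\|W\|$. Since
$Q\ne0$, this gives $\|Q\|\,\|W\|\ge1$.

Now $\|M\|\le2d+16\lambda$ and
$1-\e^{-2\Delta s}\le\Delta\min\{2s,1/\Delta\}$. Hence
$\|W\|\le C\Delta I(1/\Delta)$, which proves \eqref{eq:res}. The bound
\eqref{eq:gap} follows from Lemma~\ref{lem:Q}.
\end{proof}

\subsubsection{From the gap to decay in time}
We now combine \eqref{eq:gap} with the mirrors in space.

\begin{theorem}\label{thm:decay}
Uniformly in $\delta\in(0,1]$ and $s,\tau>0$,
\begin{equation}\label{eq:decay}
I(\tau)\le C\,\ell(\tau)^2,\qquad\Gamma(s)\le C\,\ell(s)\,s^{1-d}.
\end{equation}
\end{theorem}

\begin{proof}
\textsc{Step 1}: \emph{a bound on $\Gamma$ in terms of $I$.} We claim that
\begin{equation}\label{eq:step1}
\Gamma(s)\le C\,I(s)^{(d-2)/2}\,s^{1-d}\qquad(s>0).
\end{equation}
Let $r\ge1$ be an integer and $\tau_r=1/\Delta_r$. By the spectral
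representation and (K1),
\[
G_{\Lambda_r}(s)_{00}\le\e^{-s/(2\tau_r)}G_{\Lambda_r}(s/2)_{00}
\le\e^{-s/(2\tau_r)}\,\Gamma(s/2).
\]
Apply Theorem~\ref{thm:space} with $x=(0,0)$ and $y=(0,s)$, and bound the
reflected terms by \eqref{eq:IR}. This gives
\begin{equation}\label{eq:tube}
\Gamma(s)\le\e^{-s/(2\tau_r)}\,\Gamma(s/2)+\frac{C\,r^{2-d}}{s}.
\end{equation}
On the other hand, by \eqref{eq:gap} and \eqref{eq:chiL} there is a constant
$C_1$ such that
\[
\frac{\tau_r^2}{I(\tau_r)}\le C_1^2r^2 .
\]
Fix $\kappa>0$ so small that $C_1\kappa<1$ and
$\e^{-1/(2C_1\kappa)}\le2^{-d}$.

Suppose first that $\kappa s\ge\sqrt{I(s)}$, and choose
$r=\lfloor\kappa s/\sqrt{I(s)}\rfloor$. Then
\[
\frac{\tau_r^2}{I(\tau_r)}\le(C_1\kappa)^2\,\frac{s^2}{I(s)} .
\]
The function $\tau^2/I(\tau)$ is increasing, so $\tau_r<s$. Thus
$I(\tau_r)\le I(s)$, and the same inequality yields $\tau_r\le C_1\kappa s$.
Now \eqref{eq:tube} becomes
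\begin{equation}\label{eq:rec}
\Gamma(s)\le2^{-d}\,\Gamma(s/2)+C\,I(s)^{(d-2)/2}\,s^{1-d}.
\end{equation}
If instead $\kappa s<\sqrt{I(s)}$, then
$I(s)^{(d-2)/2}s^{1-d}\ge\kappa^{d-2}/s$, and \eqref{eq:rec} follows from
$\Gamma(s)\le C/s$. So \eqref{eq:rec} holds for every $s>0$.

In terms of $\Psi(s)=s^{d-1}\Gamma(s)$ it reads
$\Psi(s)\le\frac12\Psi(s/2)+CI(s)^{(d-2)/2}$. Since $I$ is non-decreasing and
$\Psi(0+)=0$, iteration proves \eqref{eq:step1}.

\smallskip
\noindent\textsc{Step 2}: \emph{closing the bound.} For $s\ge1$ we have
$\sqrt{I(s)}/s\le C$. Hence \eqref{eq:step1} implies, in every dimension
$d\ge3$, that
\[
\Gamma(s)\le C\sqrt{I(s)}\,s^{-2}\qquad(s\ge1).
\]
Let $\tau\ge1$. We use $I(s)\le I(\tau)$ for $s\le\tau$, and
$I(s)\le(s/\tau)I(\tau)$ for $s\ge\tau$. This gives
\begin{align*}
I(\tau)&\le2+C\sqrt{I(\tau)}\left(\int_1^\tau\frac{\dd s}s
+\tau^{1/2}\int_\tau^\infty s^{-3/2}\,\dd s\right)\\
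&=2+C\sqrt{I(\tau)}\,(2+\log\tau).
\end{align*}
Therefore $I(\tau)\le C\log^2(2+\tau)$ for all $\tau>0$. For $d=3$, this and
\eqref{eq:step1} prove \eqref{eq:decay}.

For $d\ge4$, the same two bounds show that $\int_0^\infty s\Gamma(s)\,\dd s\le C$.
Hence $I\le C$, and one more application of \eqref{eq:step1} finishes the
proof.
\end{proof}

\section{Proofs of Theorems A and B: the critical exponents}\label{S:proofs}

\subsubsection{Lower bound on the gap}
By \eqref{eq:gap} and \eqref{eq:decay}, the number $\tau=1/\Delta_L$ satisfies
$\tau\le C\chi_{\Lambda_L}^{1/2}\,\ell(\tau)$. Since $\chi_{\Lambda_L}\ge c$, it
follows that
\begin{equation}\label{eq:low}
1/\Delta_L\le C\,\chi_{\Lambda_L}^{1/2}\,\ell(\chi_{\Lambda_L}).
\end{equation}
By \eqref{eq:chiL} and (K5) we have $\chi_{\Lambda_L}\le Cm^{-2}\ell(1/m)$.
This proves the lower bound in \eqref{eq:A1} for finite $L$ and $\delta>0$. It
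extends to $\delta=0$ because $\Delta_L$ is continuous in $\lambda$. Letting
$L\to\infty$, we also get
\begin{equation}\label{eq:bulk}
\Delta_\infty\ge c\,\delta^{1/2}\,\ell(1/\delta)^{-3/2}.
\end{equation}

\subsubsection{The correlation length}
The upper bound in \eqref{eq:A2} follows from \eqref{eq:bulk} and (K6).

For the lower bound we use a standard consequence of reflection positivity. By
(K1), (K2) and the spectral representation,
\[
G(j,t)\le\min\big\{\e^{-|j|_\infty/\xi},\ \e^{-\Delta_\infty|t|}\big\}.
\]
Hence the plane sums satisfy $\limsup_nf(n)^{1/n}\le\e^{-1/\xi}$. By (K3) the
ratio $f(n+1)/f(n)$ is non-decreasing, so
\begin{equation}\label{eq:ratio}
f(n+1)\le\e^{-1/\xi}f(n)\qquad(n\ge0).
\end{equation}
It follows that $\chi\le(1+2\xi)f(0)$. On the other hand, (K4) gives
\[
f(0)=\frac1{2\pi}\int_{-\pi}^\pi\widehat B(ke_1)\,\dd k
\le\int_{-\pi}^\pi\min\{\chi,Ck^{-2}\}\,\dd k\le C\chi^{1/2}.
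\]
Thus $1+2\xi\ge c\chi^{1/2}\ge c\delta^{-1/2}$. Also $\xi$ is bounded below by
its value at $\delta=1$, which is positive. This completes the proof of
\eqref{eq:A2}.

We record one more consequence of \eqref{eq:ratio}. For integers $n\ge0$,
\begin{equation}\label{eq:tail}
\sum_{|j|_\infty>n}B(j)\le d\,\chi\,\e^{-n/\xi}.
\end{equation}

\subsubsection{Upper bound on the gap}
Let $n=\lfloor L/2\rfloor$ and $i\in\Lambda_n$. Apply \eqref{eq:space} with
$r=L$, $x=(i,0)$ and $y=(j,t)$. Integrate over $t$ and sum over
$j\in\Lambda_L$. The reflected points lie outside $\Lambda_L$, so
\eqref{eq:tail} gives
\[
\sum_{j\in\Lambda_L}B_{\Lambda_L}(i,j)\ge
\chi\big(1-(2d+1)\,d\,\e^{-n/\xi}\big).
\]
Test $B_{\Lambda_L}$ on the constant vector. Since $\xi\ge c$, we find a
constant $C_2$ such that
\begin{equation}\label{eq:box}
L\ge C_2\,\xi\quad\Longrightarrow\quad\chi_{\Lambda_L}\ge c\,\chi\ge c/\delta .
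\end{equation}

Now let $\delta\in[0,1]$ and $L<\infty$ be arbitrary, and put
\[
\delta'=\max\{\delta,\ C_3\,\ell(L)^3L^{-2}\}
\]
with a large constant $C_3$. If $\delta'>1$, then $L$ is bounded. In that case
the required bound follows from $\Delta_L\le2\lambda$, which is a consequence of
\eqref{eq:chiL} and \eqref{eq:upper}.

If $\delta'\le1$, then by \eqref{eq:A2} the hypothesis of \eqref{eq:box} holds
at the field $\lambda_c+\delta'$. Since $\chi_{\Lambda_L}$ decreases with the
field, we have $\chi_{\Lambda_L}\ge c/\delta'$ at $\lambda_c+\delta$ as well. By
\eqref{eq:upper},
\[
\Delta_L\le C\sqrt{\delta'}\le C\big(\delta^{1/2}+\ell(L)^{3/2}/L\big)
\le C\,m\,\ell(1/m)^{3/2}.
\]
The case $L=\infty$ follows by taking the limit. This proves
Theorem~\ref{thm:A}.\qed

\subsubsection{Proof of Theorem B}
The function $G_\Lambda$ is continuous in $\lambda$, and it is monotone in both
$\Lambda$ and $\lambda$. Hence $G$ at $\lambda_c$ is the increasing limit of $G$
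as $\delta\downarrow0$. So it suffices to prove the upper bound uniformly in
$\delta\in(0,1]$, and the lower bound for one suitable $\delta>0$.

\smallskip
\noindent\emph{Upper bound.} By (K2) and \eqref{eq:decay},
\[
G(i,t)\le\Gamma(|t|)\le C\,\ell(|t|)\,|t|^{1-d}.
\]
Next apply the second inequality of \eqref{eq:upper} to $a=\one_{\Lambda_n}$
and let $\Lambda\uparrow\Z^d$. By (K4) this gives
$\sum_{j,j'\in\Lambda_n}G(j-j',0)\le C(1+n)^{d+1}$. By \eqref{eq:avg},
\[
G(i,t)\le G(i,0)\le C(1+|i|)^{1-d}.
\]
Use the first bound when $|t|\ge1+|i|_\infty$, and the second otherwise.

\smallskip
\noindent\emph{Lower bound.} Fix $(i,t)$. Let $\alpha\in(0,1)$ be a small
constant, and put
\[
R=d\varrho/\alpha,\qquad\delta=R^{-2}.
\]
At this field the total integral of $G$ over $\Z^d\times\R$ is
$\chi\ge cR^2$. We show that most of it comes from points at distance of order
$R$, in both space and time.

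Let $\varphi(s)=\sum_jG(j,s)$. This is the limit of
$|\Lambda_L|^{-1}\la\one,G_{\Lambda_L}(s)\one\ra$ as $L\to\infty$. By
\eqref{eq:upper} and the spectral representation,
\[
\varphi(0)\le C\chi^{1/2},\qquad
\varphi(s+s')\le\e^{-\Delta_\infty s'}\varphi(s)\quad(s,s'\ge0).
\]
By \eqref{eq:IR}, the region $\{|j|_\infty<\alpha R\}$ contributes at most
$C\alpha^2R^2\le C\alpha^2\chi$ to the integral. The region
$\{|s|<\alpha R\}$ contributes at most $2\alpha R\varphi(0)\le C\alpha\chi$.
Fix $\alpha$ so that the two together contribute at most $\chi/4$.

Let $R'=C_4R\,\ell(R)^{3/2}$. By \eqref{eq:tail}, \eqref{eq:A2} and
\eqref{eq:bulk}, the region $\{\max(|j|_\infty,|s|)>R'\}$ contributes at most
$\chi/4$, provided that $C_4$ is large.

What is left has volume at most $C(R')^{d+1}$ and contributes at least
$\chi/2$. It therefore contains a point $(j,s)$ with
\[
G(j,s)\ge c\,R^2(R')^{-d-1}\ge c\,\ell(\varrho)^{-6}\varrho^{1-d}.
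\]
At this point $|j|_\infty\ge d\varrho\ge|i|_1$ and $|s|\ge|t|$. By (K2),
$G(i,t)\ge G(j,s)$, which proves Theorem~\ref{thm:B}.\qed

\subsubsection{A consequence for the lowest excitation}
Let $d\ge4$. By \eqref{eq:res}, \eqref{eq:decay} and \eqref{eq:sum},
\[
c\le\Delta_\Lambda\,\|Q_\Lambda\|\le2\lambda
\]
for every finite $\Lambda$ and every $\delta\in(0,1]$. So, for a suitable linear
combination of the spins, the first excited level alone carries a fixed
positive fraction of the sum rule \eqref{eq:sum}. In other words, the
quasi-particle weight stays bounded away from zero, uniformly in the volume,
as the critical point is approached. For $d=3$ the same holds with $c$ replaced
by $c\,\ell(1/\Delta_\Lambda)^{-2}$.

\end{document}
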